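\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition*}{Definition}
\newtheorem*{kawamata}{Kawamata's Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Yc}{\mathcal{Y}}
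\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\pf}{\mathfrak{p}}

\begin{document}

\title[Stable Rationality and Exceptional Collections]{Stably Rational
Irrational Varieties with Full Exceptional Collections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A conjecture attributed to Orlov predicted that a smooth projective
complex variety with a full exceptional collection is rational. Lin,
Zhang and Zhang recently disproved it with varieties that are not even
stably rational. In this paper we show that the conjecture fails for
stably rational varieties as well.
\end{abstract}

\maketitle

In 1978 Beilinson discovered that the derived category of projective
space has a full exceptional collection \cite{Be}, and in 1992 Orlov
described how derived categories change under projective bundles and
blow-ups \cite{Or}. Since then it has been hoped that the rationality
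of a variety can be read from its derived category. (See \cite{AB} and
\cite{Ku}.) The simplest expression of this hope is the conjecture,
attributed to Orlov, that a smooth projective variety with a full
exceptional collection is rational. It has been proved for forms of
toric varieties over arbitrary fields \cite{BDLM}, and for complex
surfaces when the collection consists of line bundles \cite{LZ}.

In December 2026 Lin, Zhang and Zhang found counterexamples in every
dimension at least four \cite{LZZ}. Their varieties are not stably
rational, and so they leave open the possibility that the conjecture
fails only for stable reasons: a \emph{stably rational} variety with a
full exceptional collection might always be rational. The classical
counterexamples to Zariski's cancellation problem do not decide this
question. The stably rational irrational threefolds of \cite{BCSS},
like the stably rational cubic threefolds of \cite{TZ}, are shown to be
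irrational by their intermediate Jacobians, and a nonzero intermediate
Jacobian rules out a full exceptional collection.

In this paper we answer the question in the negative. We construct
stably rational varieties which have full exceptional collections and
which are not even ruled, that is, not birational to any product
$Z\times\Pj^1$. Thus Orlov's conjecture cannot be repaired by requiring
in addition that any stable birational invariants be trivial.

Our examples have very large dimension, and we make no attempt to
minimize it. Nor do we decide the conjecture, proposed in \cite{LZZ},
that a Fano variety with a full exceptional collection is rational.

The varieties are resolutions of quotients of complex tori by
generalized quaternion groups. Three demands are made of the character
lattice, and they pull in different directions. For stable rationality
it should become free after a free module is added. For irrationality
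it should be very far from free. Finally, for the exceptional
collection it should sit inside a free module in such a way that a
certain quotient of $(\Pj^1)^d$ has terminal singularities. We now
state the results.

All varieties are defined over $\C$. Recall that a sequence
$E_1,\dots,E_r$ of objects of a triangulated category is an
\emph{exceptional collection} if $\Hom^*(E_i,E_i)=\C$ and
$\Hom^*(E_i,E_{i'})=0$ for $i>i'$, and that it is \emph{full} if it
generates the category. For a smooth projective variety the category
in question is the bounded derived category of coherent sheaves.

\begin{theorem}\label{th:main}
    For every sufficiently large power $d$ of $2$ there is a smooth
    projective variety $W$ of dimension $d$ such that
    \begin{enumerate}
        \item $W$ has a full exceptional collection;
        \item $W\times\Pj^d$ is rational; and
        \item $W$ is not ruled, and in particular is not rational.
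    \end{enumerate}
\end{theorem}

\begin{corollary}\label{co:line}
    There is an irrational smooth projective variety $X$ with a full
    exceptional collection such that $X\times\Pj^1$ is rational.
\end{corollary}

Let $d\ge 8$ be a power of $2$ and $\zeta$ a primitive $d$th root of
unity. Let $\Lambda$ be the ring
\begin{equation*}
    \Lambda=\Z[\zeta]\oplus j\Z[\zeta],\qquad j^2=-1,\quad
    j\zeta=\zeta^{-1}j.
\end{equation*}
Its subgroup of units $\Gamma=\langle\zeta,j\rangle$ is the generalized
quaternion group of order $2d$. The set
$\Bc=\{\zeta^i,\ j\zeta^i \mid 0\le i<d/2\}$ is a $\Z$-basis of
$\Lambda$, and $\Gamma=\pm\Bc$.

For a nonzero left ideal $M$ of $\Lambda$, let $T=\Spec\C[M]$ be the
$d$-dimensional torus with characters $x^m$, $m\in M$, and let $\C(M)$
be its function field. The group $\Gamma$ acts on both. Let
$N=\Hom(M,\Z)$. Using the basis dual to $\Bc$, we regard $N$ as a
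lattice with $\Z^d\subset N\subset\Q^d$.

\begin{definition*}[Wide and Tight Ideals]
    We say that $M$ is \emph{wide} if for all nonzero $m\in M$ and
    $v\in N$ there is $\gamma\in\Gamma$ with
    $|\langle\gamma m,v\rangle|>4$. We say that $M$ is \emph{tight} if
    every $v\in N\setminus\Z^d$ has at most one integer coordinate and
    satisfies $\sum|v_i|>1$.
\end{definition*}

\begin{theorem}\label{th:wide}
    Suppose that $M$ is wide, and let $W$ be any smooth projective
    variety with function field $\C(M)^\Gamma$. Let $f$ be a
    nonconstant rational function on $W$, with divisor of poles
    $(f)_\infty$. Then for some rational $t>0$ the divisor
    $K_W+t(f)_\infty$ is $\Q$-linearly equivalent to an effective
    $\Q$-divisor.
\end{theorem}

\begin{corollary}\label{co:wide}
    Such a variety $W$ has no dominant rational map to a variety $Z$,
    $0<\dim Z<d$, with uniruled general fibers.
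\end{corollary}

\begin{theorem}\label{th:tight}
    Suppose that $M$ is tight. Then $\C(M)^\Gamma$ is the function
    field of a smooth projective variety with a full exceptional
    collection.
\end{theorem}

\begin{theorem}\label{th:exist}
    If $d$ is sufficiently large, then $\Lambda$ has a left ideal $M$
    which is wide and tight and satisfies
    $M\oplus\Lambda\cong\Lambda\oplus\Lambda$.
\end{theorem}

Each of these three theorems builds on an older idea. The proof of
Theorem~\ref{th:wide} is a form of the Noether--Fano method of
Iskovskikh and Manin \cite{IM}. The necessary bound on singularities is
the Newton Polytope Lemma~\eqref{le:newton}, which we prove with
multiplier ideals, in the spirit of the bounds for theta divisors in
\cite{EL} and for invariant divisors of finite groups in \cite{CS}.

Theorem~\ref{th:tight} rests on Kawamata's description of the effect of
the toric minimal model program on derived categories (\cite{K1},
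\cite{K2}, \cite{K3}). Our varieties are not toric, and we carry his
results over with two tools. The Quotient Lemma~\eqref{le:quot}, which
is essentially due to Elagin \cite{El}, passes collections to finite
quotients, and the Local Step Lemma~\eqref{le:step} treats birational
maps that are toric only near their centers.

Behind Theorem~\ref{th:exist} is Swan's discovery that cancellation
fails for projective modules over generalized quaternion groups
\cite{Sw}. We need a quantitative version, and we obtain it by counting
with the Divisor Lemma~\eqref{le:div} and the Unit Vector
Lemma~\eqref{le:unit}. The latter is an application of the reverse
Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}. The
passage from stably isomorphic lattices to stably isomorphic fields of
invariants is classical. (See \cite{EM}.)

We collect the lemmas in section~\ref{se:lemmas}. We prove
Theorems~\ref{th:wide}, \ref{th:tight}, and \ref{th:exist} in
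sections~\ref{se:wide}, \ref{se:tight}, and \ref{se:exist}, which may
be read in any order. In section~\ref{se:main} we deduce
Theorem~\ref{th:main}.

\tableofcontents

\section{Notation and Lemmas}\label{se:lemmas}

\subsection{The Order $\Lambda$}\label{se:order}

Let $R=\Z[\zeta+\zeta^{-1}]$, the ring of integers of a totally real
field of degree $d/4$. Over this field $\Hq=\Lambda\otimes\Q$ is a
totally definite quaternion algebra, and hence a division algebra. It
follows that $M\otimes\Q=\Hq$ is an irreducible $\Q[\Gamma]$-module and
that no $\gamma\ne1$ in $\Gamma$ fixes a nonzero vector of
$M\otimes\C$ or $N\otimes\C$. The characteristic polynomial of an
element of order $e$ is therefore a power of the $e$th cyclotomic
polynomial. In particular every element of $\Gamma$ has determinant
$1$, and every nontrivial subgroup of $\Gamma$ contains $-1$.

We give $\Hq\otimes\R$ the Euclidean norm for which $\Bc$ is
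orthonormal. Left and right multiplications by elements of $\Gamma$ are
signed permutations of $\Bc$. Since quaternion conjugation inverts the
elements of $\Gamma$, the number $\|u\|^2$ is the coefficient of $1$ in
the reduced norm $\Nrd(u)=u\bar u$.

Fix a maximal $R$-order $\Mf\supset\Lambda$. The discriminant of the
$R$-basis $1,\zeta,j,j\zeta$ of $\Lambda$ is
$\pm(\zeta-\zeta^{-1})^4$, which generates an ideal of norm $16$.
Hence $[\Mf:\Lambda]$ divides $4$, and $\Hq$ splits at every odd prime
of $R$. Since the number of real places is even, $\Hq$ also splits at
the unique prime above $2$. Finally, every odd prime $\pf$ of $R$ has
$\Nm\pf\equiv\pm1\bmod d$, so that $\Nm\pf\ge d-1$.

We write $C$ for absolute constants, which may change from line to
line.

\begin{lemma}[Divisor Lemma]\label{le:div}
    Let $\beta\in\Lambda$ be nonzero, with all coefficients in
    $[-4,4]$. Then at most $C^dd^{d/8}$ left ideals of $\Mf$ contain
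    $\beta$.
\end{lemma}

\begin{proof}
    The index $n=[\Mf:\Mf\beta]$ is the absolute value of the
    determinant of right multiplication by $\beta$. By Hadamard's
    inequality, $n\le(4\sqrt d)^d$.

    For each prime $\pf$, identify the completion $\Mf_\pf$ with the
    ring of $2\times2$ matrices over $R_\pf$. Its left ideals
    containing $\beta$ correspond to the submodules of
    \begin{equation*}
        R_\pf^2/R_\pf^2\beta\cong R/\pf^{s_\pf}\oplus R/\pf^{t_\pf},
        \qquad s_\pf\le t_\pf,
    \end{equation*}
    and $n=\prod(\Nm\pf)^{2(s_\pf+t_\pf)}$. A submodule is determined
    by its projection to the second summand, its intersection with the
    first, and a homomorphism from a cyclic module to a quotient of the
    first. The number of ideals is therefore at most
    \begin{equation*}
        \prod_\pf(t_\pf+1)^2(\Nm\pf)^{s_\pf}\le
        n^{1/4}\prod_\pf(t_\pf+1)^2.
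    \end{equation*}
    Since $(d-1)^2\ge4\sqrt d$, the sum of the $t_\pf$ over odd $\pf$
    is at most $d$. These primes contribute at most $4^d$ to the last
    product, and the prime above $2$ contributes at most
    $(1+\log_2n)^2$. The lemma follows.
\end{proof}

\begin{lemma}[Unit Vector Lemma]\label{le:unit}
    Let $L\subset\Hq$ be a lattice of rank $d$ with $L\Gamma=L$ and
    with covolume at least $\rho^{-d}$. Then the number of $u\in L$
    with $\|u\|=1$ is at most
    \begin{equation*}
        2\exp\left(100\pi(\log d+2)^2\rho^2\right).
    \end{equation*}
\end{lemma}

\begin{proof}
    Write $\det L'$ for the covolume of a lattice $L'$ in its real
    span. Among the nonzero sublattices $L'\subset L$ which minimize
    $(\det L')^{1/\operatorname{rank}L'}$ there is one which contains
    all the others. (See \cite{Gr}.) It is stable under the
    isometries of $L$, and so under right multiplication by $\Gamma$.
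    Since $\Hq$ is a division algebra, it has rank $d$, and by
    minimality it equals $L$. Hence every nonzero sublattice of
    $\rho L$ has covolume at least $1$.

    For a lattice of rank $d$ with this property, the main theorem of
    \cite{RS} states that
    \begin{equation*}
        \sum_{y\in\rho L}\exp\left(-100\pi(\log d+2)^2\|y\|^2\right)
        \le\frac32.
    \end{equation*}
    We keep only the terms with $\|y\|=\rho$.
\end{proof}

\subsection{Laurent Polynomials}\label{se:laurent}

Let $\omega$ be the translation invariant volume form on $T$ given by a
basis of $M$. By a \emph{divisor over $T$} we mean a prime divisor $E$
on some normal variety with function field $\C(M)$. We attach to it
\begin{equation*}
    A(E)=1+\ord_E\omega\ge0
    \quad\text{and}\quad
    v_E\in N,\ \ \langle m,v_E\rangle=\ord_Ex^m.
\end{equation*}
If $X$ is a smooth projective toric compactification of $T$ with
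reduced boundary $B$, then $\dv\omega=-B$, and $A(E)$ is the log
discrepancy of $E$ for the pair $(X,B)$. We follow \cite{KM} for
singularities of pairs.

\begin{lemma}[Newton Polytope Lemma]\label{le:newton}
    Let $g\in\C[M]$ be nonzero, with Newton polytope $P$, and let
    $s>0$ be rational. Suppose that $s(P-P)\cap M=\{0\}$. Then for
    every divisor $E$ over $T$
    \begin{equation*}
        s\left(\ord_Eg-\min_{u\in P}\langle u,v_E\rangle\right)\le A(E).
    \end{equation*}
\end{lemma}

\begin{proof}
    Choose $X$ as above with fan refining the normal fan of $P$, and
    let $D_P$ be the nef invariant divisor with polytope $P$. Then
    $D=\dv g+D_P$ is effective and contains no fixed point of $T$. Its
    order along $E$ is the expression in parentheses. We must therefore
    show that $(X,B+sD)$ is log canonical.

    The $n$th power map of $T$ extends to a finite morphism
    $[n]\colon X\to X$ with $[n]^*(K_X+B)=K_X+B$. By
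    \cite[Proposition~5.20]{KM} it is enough to show that $(X,B+sD_n)$
    is log canonical for one $n$, where $D_n=[n]^*D\sim nD_P$.

    Fix a very ample invariant divisor $H$ such that $H+B$ is ample,
    let $P_H$ be its polytope, and set
    \begin{equation*}
        P_n=\lceil sn\rceil P+(d+1)P_H.
    \end{equation*}
    The compact sets $\frac1n(P_n-P_n)$ converge to $s(P-P)$. Hence we
    may choose $n$ such that no two distinct points of $P_n$ are
    congruent modulo $nM$.

    For rational $0<\epsilon<1$ let $\Jc$ be the multiplier ideal of
    $\Delta=(1-\epsilon)B+sD_n$. Set $L=B+\lceil sn\rceil D_P+H$. Then
    $L-\Delta$ is ample. By Nadel's vanishing theorem and
    Castelnuovo--Mumford regularity (see \cite[\S9.4]{La}), the sheaf
    \begin{equation*}
        \Jc\otimes\Oc(K_X+L+dH)=
        \Jc\otimes\Oc\left(\lceil sn\rceil D_P+(d+1)H\right)
    \end{equation*}
    is generated by its global sections. These sections are Laurent
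    polynomials supported in $P_n$.

    Now $\Delta$ is invariant under translation by the $n$-torsion
    subgroup of $T$, and so the space of sections is spanned by
    eigenvectors of this subgroup. An eigenvector is supported in one
    coset of $nM$, and by our choice of $n$ it is a monomial. Hence
    $\Jc$ is $T$-invariant. If its zero set were nonempty, it would
    contain a fixed point of $T$. But $D_n$ avoids the fixed points,
    and $(1-\epsilon)B$ has trivial multiplier ideal. Therefore
    $\Jc=\Oc_X$ for every $\epsilon$, and $(X,B+sD_n)$ is log
    canonical.
\end{proof}

\subsection{Exceptional Collections on Quotients}\label{se:quot}

A normal variety $Y$ with quotient singularities is the coarse space of
a canonical smooth Deligne--Mumford stack $\Yc$, which is isomorphic to
$Y$ over the smooth locus. We write $\D(Y)$ for the bounded derived
category of coherent sheaves on $\Yc$. If $Y$ is smooth, this is the
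usual derived category. If a finite group $H$ acts on a smooth variety
$X$, freely in codimension one, then $\D(X/H)$ is the derived category
of $H$-equivariant sheaves on $X$.

When a finite group $G$ acts on $Y$, we call an exceptional collection
in $\D(Y)$ \emph{$G$-stable} if $G$ permutes the isomorphism classes of
its members.

\begin{lemma}[Quotient Lemma]\label{le:quot}
    Let a finite group $G$ act on a smooth projective variety $X$, and
    let $H$ be a normal subgroup acting freely in codimension one. If
    $\D(X)$ has a $G$-stable full exceptional collection, then
    $\D(X/H)$ has a $G/H$-stable full exceptional collection.
\end{lemma}

\begin{proof}
    Draw an arrow $E\to F$ between distinct members of the collection
    when $\Hom^*(E,F)\ne0$. This graph has no oriented cycle. It has no
    oriented path of positive length between members of one $H$-orbit
    either, since translates of such a path would form a cycle. Hence
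    the members of an $H$-orbit are mutually orthogonal, and the orbits
    may be ordered so that all arrows go forward.

    Let $\Ind E\in\D(X/H)$ be $\bigoplus_{h\in H}h^*E$ with its natural
    linearization. The functor $\Ind$ is left adjoint to the forgetful
    functor, so that
    \begin{equation*}
        \Hom^*(\Ind E,\Ind F)=\bigoplus_{h\in H}\Hom^*(E,h^*F).
    \end{equation*}
    For $F=E$ this algebra lies in degree zero and is a twisted group
    algebra of the stabilizer of $E$, and so it is semisimple. The
    nonisomorphic indecomposable summands of $\Ind E$ are therefore
    exceptional and mutually orthogonal. Taking them orbit by orbit, we
    obtain an exceptional collection. An object right orthogonal to
    every $\Ind E$ is zero by adjunction, and so the collection is
    full. It is $G/H$-stable because $G$ permutes the objects $\Ind E$.
\end{proof}

\subsection{Locally Toric Steps}\label{se:steps}

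Let $\varphi\colon Y\dashrightarrow Y^-$ be a birational map of normal
projective varieties with quotient singularities. Let $p$ and $p^-$ be
the projections to $\Yc$ and $\Yc^-$ from the normalization of the
closure of the graph of $\varphi$ in $\Yc\times\Yc^-$. Using derived
functors, set
\begin{equation*}
    \Phi=p_*(p^-)^*\colon\D(Y^-)\to\D(Y).
\end{equation*}
If a group acts on $Y$ and $Y^-$ and commutes with $\varphi$, then its
elements commute with $\Phi$ up to isomorphism.

We call $\varphi$ an \emph{elementary step} if $Y$ is a projective
simplicial toric variety and $\varphi$ is the divisorial contraction or
the flip of a $K_Y$-negative extremal ray. (See \cite{Re1} for the
toric minimal model program.)

\begin{kawamata}
    For an elementary step, $\Phi$ is fully faithful, and the right
    orthogonal of its image is generated by an exceptional collection.
    If $Y$ is smooth and $\varphi$ contracts a divisor to a point, then
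    the collection consists of line bundles on that divisor.
\end{kawamata}

Full faithfulness is \cite[Theorem~4.2]{K1}. The orthogonal is
decomposed into derived categories of projective toric stacks in
\cite[\S\S5--6]{K2}, and these have full exceptional collections by
\cite[Theorem~1.1]{K2}. The last assertion is the case of
\cite[Theorem~5.2]{K2} in which the center is a point. (See also
\cite[Theorem~1]{K3}.)

Given closed subsets $Z\subset S$ and $Z'\subset S'$, a \emph{common
neighborhood} of $Z$ and $Z'$ is a pair of \'etale maps
$S\leftarrow U\to S'$ for which $Z$ and $Z'$ have the same preimage,
and this preimage maps isomorphically to each of them.

Suppose that $\varphi$ is a map over a projective variety $S$ and is an
isomorphism over the complement of pairwise disjoint closed sets
$Z_1,\dots,Z_r\subset S$. We call $\varphi$ a \emph{locally toric step
with centers} $Z_l$ if the following holds for each $l$. There is an
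elementary step $\varphi'$ over a projective variety $S'$, which is an
isomorphism over the complement of a closed set $Z'\subset S'$, and
$\varphi$ and $\varphi'$ become isomorphic over a common neighborhood
of $Z_l$ and $Z'$.

\begin{lemma}[Local Step Lemma]\label{le:step}
    For a locally toric step, $\Phi$ is fully faithful and there is a
    semiorthogonal decomposition
    \begin{equation*}
        \D(Y)=\left\langle\,\Cc_1\oplus\dots\oplus\Cc_r,\
        \Phi\D(Y^-)\right\rangle.
    \end{equation*}
    Here $\Cc_l$ consists of the objects of the right orthogonal which
    are supported over $Z_l$. The common neighborhood identifies
    $\Cc_l$ with the right orthogonal for $\varphi'$. In particular
    $\Cc_l$ is generated by an exceptional collection.
\end{lemma}

\begin{proof}
    As a Fourier--Mukai functor between smooth proper stacks, $\Phi$
    has both adjoints. By \'etale excision (see \cite[2.6.3]{TT} and
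    \cite{HR}), the common neighborhood identifies the objects
    supported over $Z_l$ with the objects supported over $Z'$, on both
    sides of the step. By flat base change these equivalences commute
    with the functors $\Phi$ of $\varphi$ and $\varphi'$.

    The simple sheaves at the closed points of $\Yc^-$ form a spanning
    class. By \cite[Theorem~2.3]{Br}, $\Phi$ is fully faithful if it is
    bijective on $\Hom^*(F,F')$ for all such sheaves $F$ and $F'$. If
    both lie over the same $Z_l$, this follows from Kawamata's Theorem.
    If neither lies over a center, it holds because $\varphi$ is an
    isomorphism there. In the remaining cases both groups vanish, since
    the supports have disjoint images in $S$.

    An object of the right orthogonal is orthogonal to all simple
    sheaves away from the centers. It is therefore supported over
    $\bigcup Z_l$, and the orthogonal is the direct sum of the $\Cc_l$.
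    Let $E$ be supported over $Z_l$. Applying the spanning property to
    the image of $E$ under the right adjoint of $\Phi$, we see that
    $E\in\Cc_l$ if and only if $\Hom^*(\Phi F,E)=0$ for every simple
    sheaf $F$ over $Z_l$. The same description holds for $\varphi'$,
    and the two descriptions correspond.
\end{proof}

\section{Wide Ideals and Proofs of Theorem~2 and Corollary~2}
\label{se:wide}

\begin{proof}[Proof of Theorem~{\rm\ref{th:wide}}]
    Write $f=g_1/g_0$ with $g_0,g_1\in\C[M]$ coprime, and let $P$ be
    the convex hull of the union of their supports. Since $f$ is
    $\Gamma$-invariant, each $\gamma\in\Gamma$ multiplies $g_0$ and
    $g_1$ by the same unit $c_\gamma x^{m_\gamma}$. Hence
    $\gamma P=P+m_\gamma$. Let $u_0\in M\otimes\Q$ be the average of
    the vertices of $P$. Then $\gamma u_0=u_0+m_\gamma$, and $P-u_0$ is
    $\Gamma$-invariant. For sufficiently divisible $r>0$, the function
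    \begin{equation*}
        \psi=x^{-ru_0}g_0^r
    \end{equation*}
    is $\Gamma$-invariant, and so it is a rational function on $W$.

    Because $f$ is not constant, $P$ is not a point, and by
    irreducibility it has dimension $d$. Since $-1\in\Gamma$, the
    formula
    \begin{equation*}
        h(v)=-\min_{u\in P}\langle u-u_0,v\rangle
    \end{equation*}
    defines a norm on $N\otimes\R$. Let $\mu=h(v_0)$ be its least value
    on $N\setminus\{0\}$. This is a positive rational number.

    If $m\in(2/\mu)(P-P)$, then $|\langle\gamma m,v_0\rangle|\le4$ for
    all $\gamma\in\Gamma$. As $M$ is wide, $(2/\mu)(P-P)$ contains no
    nonzero element of $M$. For a divisor $E$ over $T$ set
    \begin{equation*}
        \epsilon(E)=\min(\ord_Eg_0,\ord_Eg_1)-
        \min_{u\in P}\langle u,v_E\rangle.
    \end{equation*}
    A general linear combination of $g_0$ and $g_1$ has Newton polytope
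    $P$, and so the Newton Polytope Lemma~\eqref{le:newton} gives
    \begin{equation}\label{eq:lc}
        \epsilon(E)/\mu\le A(E)/2.
    \end{equation}

    Let $F$ be a prime divisor of $W$, and let $E$ be a prime divisor
    above it on the normalization of $W$ in $\C(M)$. Let $e$ be the
    ramification index, which is the order of the cyclic inertia group
    $I\subset\Gamma$. We claim that
    \begin{equation}\label{eq:claim}
        A(E)-e\ge\frac{\epsilon(E)-h(v_E)}{\mu}.
    \end{equation}

    First suppose that $v_E\ne0$. Since $I$ fixes $v_E$, we have $e=1$.
    Moreover $h(v_E)\ge\mu$, and \eqref{eq:claim} follows from
    \eqref{eq:lc}.

    Now suppose that $v_E=0$, so that $E$ has a center on $T$. The
    group $I$ fixes this center pointwise, and the fixed points of $-1$
    are isolated. If the center is a divisor, then $e=1$ and $A(E)=1$,
    and $\epsilon(E)=0$ because $g_0$ and $g_1$ are coprime. Thus
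    \eqref{eq:claim} holds. If the center has codimension at least two,
    then by \eqref{eq:lc} it is enough to show that $A(E)\ge2e$. This
    is clear when $e=1$, since $T$ is smooth.

    When $e>1$ the center is a point. The eigenvalues of a generator of
    $I$ on the cotangent space come in mutually inverse pairs. Choose
    local coordinates $z_1,\dots,z_d$ which are eigenfunctions, with
    each product $z_{2i-1}z_{2i}$ invariant under $I$. The order of
    such a product along $E$ is a positive multiple of $e$. The form
    $\omega$ is a unit times $z_1\cdots z_d\bigwedge_i dz_i/z_i$, and
    the last factor has at most a simple pole along $E$. Therefore
    \begin{equation*}
        A(E)\ge\sum_i\ord_Ez_i\ge de/2\ge2e,
    \end{equation*}
    and the claim is proved.

    The form $\omega$ is $\Gamma$-invariant and so descends to $W$,
    with $A(E)=e(1+\ord_F\omega)$. Furthermore
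    \begin{align*}
        \epsilon(E)-h(v_E)
        &=\min(\ord_Eg_0,\ord_Eg_1)-\langle u_0,v_E\rangle\\
        &=e\left(\tfrac1r\ord_F\psi+\min(0,\ord_Ff)\right).
    \end{align*}
    Dividing \eqref{eq:claim} by $e$ and letting $F$ vary, we obtain
    \begin{equation*}
        \dv\omega+\frac1\mu(f)_\infty-\frac1{r\mu}\dv\psi\ge0
    \end{equation*}
    on $W$. This proves the theorem with $t=1/\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{co:wide}}]
    After changing models we may assume that the map is a morphism
    $W\to Z$ of smooth projective varieties. Apply
    Theorem~\ref{th:wide} to a nonconstant $f\in\C(Z)$. A component $F$
    of a general fiber is smooth, is disjoint from $(f)_\infty$, and is
    not contained in the effective divisor given by the theorem. Hence
    a positive multiple of $K_F=K_W|_F$ has a nonzero section, and $F$
    is not uniruled.
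\end{proof}

\section{Tight Ideals and Proof of Theorem~3}\label{se:tight}

Throughout this section $M$ is tight. We first resolve the
singularities at the boundary of $T$, then those caused by $-1$, and
finally those caused by the rest of $\Gamma$.

Let $X_0$ be the toric variety for the lattice $N$ and the fan of the
orthants of $\R^d$. Thus $X_0$ is the quotient of $(\Pj^1)^d$ by the
finite group $N/\Z^d$, and $\Gamma$ acts on it. We call the fixed
points of $T$ in $X_0$ \emph{vertices} and the invariant curves
\emph{edges}.

\begin{proposition}\label{pr:start}\
    \begin{enumerate}
        \item $X_0$ is terminal and is smooth outside the edges.
        \item If $Z$ is a vertex or an edge, then $\gamma Z\cap Z$ is
        empty for all $\gamma\ne1$ in $\Gamma$.
        \item $\D(X_0)$ has a $\Gamma$-stable full exceptional
        collection.
    \end{enumerate}
\end{proposition}

\begin{proof}
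    (1). By tightness the only points of $N$ with $\sum|v_i|\le1$ are
    $0$ and the standard basis vectors and their negatives. Hence these
    vectors are primitive and $X_0$ is terminal. A point of $N$ with
    two zero coordinates lies in $\Z^d$, and so every cone of dimension
    at most $d-2$ is smooth.

    (2). The vertices correspond to the sign vectors in $\{\pm1\}^d$,
    and the two ends of an edge differ in one coordinate. It is enough
    to show that $\gamma\ne1$ changes at least two coordinates of every
    sign vector. Now $\gamma$ is a signed permutation with no nonzero
    fixed vector, so the product of the signs along each of its cycles
    is $-1$. It follows that $\gamma$ changes at least one coordinate
    in each cycle, and that a cycle of length $l$ has order $2l$. Since
    $\gamma$ has order at most $d$, there are at least two cycles.

    (3). The line bundles $\Oc(\epsilon_1,\dots,\epsilon_d)$,
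    $\epsilon_i\in\{0,1\}$, form a full exceptional collection on
    $(\Pj^1)^d$ which is stable under all automorphisms. By tightness,
    a nontrivial element of $N/\Z^d$ acts nontrivially on at least
    $d-1$ factors. Apply the Quotient Lemma~\eqref{le:quot} with
    $H=N/\Z^d$ and $G=H\rtimes\Gamma$.
\end{proof}

Let $X\to X_0$ be a functorial resolution of singularities. (See
\cite{Ko}.) It is projective, it is an isomorphism outside the edges,
and it is equivariant for $T\rtimes\Gamma$. In particular $X$ is toric.

\begin{proposition}\label{pr:toric}
    $\D(X)$ has a $\Gamma$-stable full exceptional collection.
\end{proposition}

\begin{proof}
    We run a $\Gamma$-equivariant minimal model program for $X$ over
    $X_0$. Suppose that we have reached a projective simplicial toric
    variety $Y$ with a $\Gamma$-equivariant toric morphism to $X_0$
    which is an isomorphism outside the edges, and that $K_Y$ is not
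    nef over $X_0$.

    The cone of curves of $Y$ over $X_0$ is polyhedral, and its
    $\Gamma$-invariant part has a $K_Y$-negative extremal ray. An
    invariant supporting divisor of this ray cuts out a face
    $\mathcal F$ of the whole cone. Let $\rho_1,\dots,\rho_r$ be the
    extremal rays of $\mathcal F$. They are $K_Y$-negative, they are
    permuted by $\Gamma$, and all nonzero classes in $\mathcal F$ have
    the same $\Gamma$-average up to a positive factor. The locus of
    $\rho_l$ is the closure of an orbit of $T$, and so its image $Z_l$
    in $X_0$ is a vertex or an edge.

    Since $X_0$ is $\Q$-factorial, the class of a curve contracted over
    $X_0$ is determined by its degrees on the exceptional prime
    divisors of $Y\to X_0$. Each of these divisors maps onto a vertex
    or an edge. By Proposition~\ref{pr:start}(2),
    \begin{equation}\label{eq:one}
        \begin{gathered}
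        \text{a fiber of $Y\to X_0$ meets at most one member}\\
        \text{of each $\Gamma$-orbit of exceptional divisors.}
        \end{gathered}
    \end{equation}
    We draw two conclusions.

    First, the $Z_l$ are pairwise disjoint. Indeed by \eqref{eq:one}
    the class of a curve in a given fiber is determined by its degrees
    on the orbit sums of exceptional divisors, and hence by its
    $\Gamma$-average. Two rays $\rho_l$ represented in the same fiber
    are therefore equal.

    Second, every irreducible curve $\Sigma$ with class in
    $\mathcal F$ has class in one of the $\rho_l$. Write
    $\Sigma\equiv\sum a_l\Sigma_l$, with $a_l\ge0$ and $\Sigma_l$ an
    irreducible curve spanning $\rho_l$. On a given orbit sum, all
    these curves have degrees of the same sign. By \eqref{eq:one}, each
    curve has nonzero degree on at most one member of the orbit. No
    cancellation can then occur in the sum, and so every $\Sigma_l$
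    with $a_l>0$ has nonzero degree on the same exceptional divisors as
    $\Sigma$. Since the $\Gamma$-averages are proportional, so are the
    classes of $\Sigma_l$ and $\Sigma$.

    Hence over the complement of $\bigcup_{l'\ne l}Z_{l'}$ the
    contraction of $\mathcal F$ agrees with the contraction of
    $\rho_l$. Let $Y^-$ be the relative canonical model of $Y$ over the
    contraction of $\mathcal F$. It is projective and carries an action
    of $T\rtimes\Gamma$, and over each of these open sets it agrees
    with the result of the elementary step for $\rho_l$. Thus $Y^-$ is
    simplicial, and $Y\dashrightarrow Y^-$ is a $\Gamma$-equivariant
    locally toric step over $X_0$ with centers $Z_l$.

    By Proposition~\ref{pr:start}(2), $\Gamma$ permutes the centers
    freely. In the Local Step Lemma~\eqref{le:step}, choose an
    exceptional collection generating $\Cc_l$ for one $l$ in each
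    orbit, and use its translates for the others. We see that if
    $\D(Y^-)$ has a $\Gamma$-stable full exceptional collection, then
    so has $\D(Y)$.

    No step adds a ray to the fan or decreases a discrepancy, and each
    step increases some discrepancy. Since there are only finitely many
    fans on the given rays, the program stops at a variety $Y$ with
    $K_Y$ nef over $X_0$. Because $X_0$ is terminal, the negativity
    lemma \cite[Lemma~3.39]{KM} shows that $Y\to X_0$ has no
    exceptional divisor. A simplicial fan has no proper subdivision
    with the same rays, and so $Y=X_0$. We conclude with
    Proposition~\ref{pr:start}(3).
\end{proof}

An element of $\Gamma$ which fixes a boundary point of $X$ preserves a
nonzero cone and fixes the sum of its primitive generators. Hence
$\Gamma$ acts freely on the boundary. Since every nontrivial subgroup
contains $-1$, the action of $\Gamma$ on $X$ is free outside the
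$2$-torsion subgroup $T[2]$. Let $\hat X$ be the blow-up of $X$ at
$T[2]$, and set
\begin{equation*}
    X^+=\hat X/\{\pm1\},\qquad \bar\Gamma=\Gamma/\{\pm1\}.
\end{equation*}
Since $-1$ acts on $\hat X$ as a reflection along the exceptional
divisors, $X^+$ is smooth.

\begin{proposition}\label{pr:half}
    $\D(X^+)$ has a $\bar\Gamma$-stable full exceptional collection.
\end{proposition}

\begin{proof}
    By Proposition~\ref{pr:toric} and the Quotient
    Lemma~\eqref{le:quot}, $\D(X/\{\pm1\})$ has such a collection. Let
    $x_1,\dots,x_d$ be a basis of characters of $T$. At a point
    $\tau\in T[2]$ the functions
    $(x_i-x_i(\tau))/(x_i+x_i(\tau))$ are coordinates on which $-1$
    acts by a change of sign. Hence $X^+\to X/\{\pm1\}$ is a locally
    toric step. Its model at every center is the blow-up of the
    singular point of $\Pj(1,\dots,1,2)$, which is an elementary step
    because $d>2$.

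    By Kawamata's Theorem and the Local Step Lemma~\eqref{le:step}, we
    complete the image of our collection by line bundles on the
    exceptional divisors $\Pj^{d-1}$, of the same degrees on each
    divisor. (Compare \cite{KPS}.) These sheaves are permuted by
    $\bar\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{th:tight}}]
    Let $Y=X^+/\bar\Gamma=\hat X/\Gamma$, a projective variety with
    function field $\C(M)^\Gamma$. We begin by describing its
    singularities.

    Let $\tau\in T[2]$ have stabilizer $H\subset\Gamma$. The tangent
    space at $\tau$ is $V=N\otimes\C$, and the exceptional divisor over
    $\tau$ is the space $\Pj(V)$ of lines in $V$. The stabilizer in $H$
    of a line acts faithfully on the line and so is cyclic. It is
    larger than $\{\pm1\}$ exactly when it contains an element $g$
    acting on the line by $\sqrt{-1}$, and then $g$ is unique. Thus the
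    points of $X^+$ over $\tau$ with nontrivial stabilizer in
    $\bar\Gamma$ form the disjoint union of the spaces $\Pj(V_g)$.
    Here $g$ runs through the elements of order $4$ in $H$, and $V_g$
    is the $\sqrt{-1}$-eigenspace of $g$, of dimension $d/2$.

    In particular $\bar\Gamma$ acts freely in codimension one on $X^+$.
    By Proposition~\ref{pr:half} and the Quotient
    Lemma~\eqref{le:quot}, $\D(Y)$ has a full exceptional collection.

    The stabilizer of $\Pj(V_g)$ is the centralizer $G$ of $g$ in $H$,
    which is cyclic. The singular locus of $Y$ is a disjoint union of
    sets $Z$, each the image of some $\Pj(V_g)$. Diagonalizing $G$, we
    see that
    \begin{equation*}
        Y'=\left(\Bl_0\Pj(V\oplus\C)\right)/G
    \end{equation*}
    is a projective simplicial toric variety, and that $Z'=\Pj(V_g)/G$
    is an invariant connected component of its singular locus. Choose a
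    $G$-stable open neighborhood $U$ of $\tau$ and a $G$-equivariant
    \'etale map $U\to V$ sending $\tau$, and no other point, to $0$.
    The stabilizers of the points of $\Pj(V_g)$ lie in $G$. Therefore
    the maps from $(\Bl_\tau U)/G$ to $Y$ and to $Y'$ are \'etale and
    injective along $\Pj(V_g)/G$, and after shrinking they give a
    common neighborhood of $Z$ and $Z'$.

    We claim that $Y'$ is terminal along $Z'$. Near $Z'$ it is the
    quotient of the smooth variety $(\Bl_0V)/\{\pm1\}$ by
    $G/\{\pm1\}$. By the Reid--Tai criterion \cite{Re2}, we must show
    that each $\gamma\in G\setminus\{\pm1\}$ has age greater than $1$
    at each of its fixed points. (The age is $\sum\theta_i$, where the
    $\exp(2\pi\sqrt{-1}\,\theta_i)$, $0\le\theta_i<1$, are the
    eigenvalues on the tangent space.) Let $\xi$ be the eigenvalue of
    $\gamma$ on the fixed line. The eigenvalues on the tangent space of
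    $\Pj(V)$ are the ratios $\xi'/\xi$, where $\xi'$ runs through the
    eigenvalues on $V$ and one ratio equal to $1$ is omitted. Since the
    order of $\gamma$ is a power of $2$ greater than $2$, the $\xi'$
    fall into $d/2$ pairs $\pm\xi'$. Each pair contributes at least
    $1/2$. The age is thus at least $d/4>1$, as claimed.

    Take a projective toric morphism $Y'_0\to Y'$ which is a resolution
    near $Z'$ and an isomorphism outside $Z'$, and run the minimal
    model program over $Y'$. By the claim it ends at $Y'$, just as in
    the proof of Proposition~\ref{pr:toric}. We obtain elementary steps
    \begin{equation*}
        Y'_0\dashrightarrow Y'_1\dashrightarrow\cdots\dashrightarrow
        Y'_k=Y',
    \end{equation*}
    all of them isomorphisms outside $Z'$. Since $Y'$ is
    $\Q$-factorial, each $Y'_i$ has an effective exceptional divisor
    which is antiample over $Y'$. Hence $Y'_i$ is the blow-up of an
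    ideal whose zero set lies in $Z'$. The common neighborhood
    transfers this ideal to $Y$, and we let $Y_i$ be its blow-up there.

    The $Y_i$ are normal projective varieties with quotient
    singularities, $Y_k=Y$, and $Y_0$ is smooth over $Z$. Each
    $Y_i\dashrightarrow Y_{i+1}$ is a locally toric step over $Y$ with
    center $Z$. By the Local Step Lemma~\eqref{le:step}, $\D(Y_0)$ has
    a full exceptional collection. The other components of the singular
    locus have not been touched, and we treat them one after another in
    the same way. The result is the required smooth projective variety.
\end{proof}

\section{Stably Free Ideals and Proof of Theorem~4}\label{se:exist}

Let $b$ be the least even integer with $b\ge d^{1/6}$, and set
\begin{equation*}
    a=b^2,\qquad Q=a^{d/2}+1.
\end{equation*}
Then $Q$ is odd and $d^{1/3}\le a\le9d^{1/3}$. Modulo any prime $\ell$
dividing $Q$, the order of $b$ is $2d$. Hence $\ell\ge2d+1$ and the
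order of $a$ is $d$. In particular $a-a^{-1}$ is a unit modulo $Q$.

We make $\Omega=(\Z/Q\Z)^2$ into a $\Lambda$-module by
\begin{equation*}
    \zeta(x,y)=(ax,a^{-1}y),\qquad j(x,y)=(-y,x).
\end{equation*}
Since $a-a^{-1}$ is a unit, the image of $\Z[\zeta]$ in $\End(\Omega)$
consists of all diagonal matrices, and $\Lambda$ maps onto
$\End(\Omega)$. For $c\in\Z/Q\Z$ let
\begin{equation*}
    M_c=\{\lambda\in\Lambda\mid\lambda(1,c)=0\},
\end{equation*}
and let $N_c$ be the dual lattice. Then $\Lambda/M_c\cong\Omega$, and
different $c$ give different ideals.

\begin{proposition}\label{pr:free}
    For every $c$ we have $M_c\oplus\Lambda\cong\Lambda\oplus\Lambda$.
\end{proposition}

\begin{proof}
    The ideal $M_0$ contains $\Lambda(\zeta-a)$, and both have index
    $Q^2$. Hence $M_0\cong\Lambda$. Since
    $\Lambda/M_c\cong\Lambda/M_0$, Schanuel's lemma gives
    $M_c\oplus\Lambda\cong M_0\oplus\Lambda$.
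\end{proof}

We call $c$ \emph{admissible} if, modulo each prime $\ell$ dividing
$Q$, it is neither zero nor a power of $a$. At least one third of the
residues modulo $\ell$ are allowed. Since $Q\le(2d)^d$, there are at
most $d$ such primes, and the number of admissible $c$ is at least
\begin{equation}\label{eq:many}
    3^{-d}Q\ge3^{-d}d^{d/6}.
\end{equation}
Now let $q$ be a divisor of $Q$ with $k$ distinct prime factors. By the
Chinese Remainder Theorem, the proportion of the admissible $c$ which
lie in a given class modulo $q$ is at most
\begin{equation}\label{eq:class}
    3^k/q\le q^{-1/2}.
\end{equation}

\begin{proposition}\label{pr:tight}
    The proportion of admissible $c$ for which $M_c$ is tight tends to
    $1$ as $d\to\infty$.
\end{proposition}

\begin{proof}
    The images of the elements of $\Bc$ in $\Omega$ are
    \begin{equation*}
        (a^i,a^{-i}c)\quad\text{and}\quad(-a^{-i}c,a^i),
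        \qquad0\le i<d/2.
    \end{equation*}
    Up to sign, the determinant of two of these vectors is either
    $c(a^{i-i'}-a^{i'-i})$ with $i\ne i'$, or
    $a^{i+i'}+c^2a^{-i-i'}$. For admissible $c$ these are units modulo
    $Q$, because $-1=(a^{d/4})^2$. Hence any two of the vectors
    generate $\Omega$. Since $N_c/\Z^d=\Hom(\Omega,\Q/\Z)$, a vector of
    $N_c$ with two integer coordinates lies in $\Z^d$. This is the
    first condition for tightness.

    Call $v\in\Q^d\setminus\Z^d$ \emph{short} if the absolute values of
    its coordinates are at most $1/2$ and have sum at most $1$. If the
    second condition fails for $M_c$, then by reducing coordinates
    modulo $\Z$ we find a short vector in $N_c$.

    Let $v\in N_c$ be short. For all $i\in\Z$ write
    $v_i=\langle\zeta^i,v\rangle$ and $v'_i=\langle j\zeta^i,v\rangle$.
    There are $s,t\in\Z/Q\Z$ such that
    \begin{equation}\label{eq:coords}
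        Qv_i\equiv sa^i+tca^{-i},\qquad Qv'_i\equiv ta^i-sca^{-i}
        \pmod Q.
    \end{equation}
    We make three observations.

    First, there are few such $v$. By \eqref{eq:coords} the $d$ numbers
    \begin{equation*}
        (a^2+1)v_i-a(v_{i-1}+v_{i+1}),\qquad
        (a^2+1)v'_i-a(v'_{i-1}+v'_{i+1}),
    \end{equation*}
    $0\le i<d/2$, are integers. Their absolute values have sum at most
    $(a+1)^2$, and they determine $v$ because $a^2+1>2a$. Hence at most
    $(2d+1)^{(a+1)^2}$ short vectors lie in the union of the $N_c$.

    Second, let $q$ be the order of $v$ modulo $\Z^d$, which is the
    order of $(s,t)$ in $(\Z/Q\Z)^2$. Taking $i=0,1$ in
    \eqref{eq:coords}, we see that $v$ determines $s$, $t$, $sc$, and
    $tc$. Hence $v$ determines $c$ modulo $q$.

    Third, $q\ge2^{d/8}$. Indeed one of $\sum v_i\zeta^i$ and
    $\sum v'_i\zeta^i$, summed over $0\le i<d/2$, is nonzero; call it
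    $\xi$. Let $\mathfrak d$ be the ideal of $\Z[\zeta]$ generated by
    $q$ and $a^2+1-a\zeta-a\zeta^{-1}$. Then
    $\xi\mathfrak d\subset\Z[\zeta]$. Modulo $\mathfrak d$ the element
    $\zeta$ satisfies a monic quadratic equation over $\Z/q\Z$, so that
    $\Nm\mathfrak d\le q^2$ and $|\Nm\xi|\ge q^{-2}$. On the other
    hand, the mean of $|\xi|^2$ over the $d/2$ complex embeddings of
    $\Q(\zeta)$ is the sum of the squares of the coefficients of $\xi$,
    which is at most $1/2$. By the inequality of the arithmetic and
    geometric means, $|\Nm\xi|\le2^{-d/4}$. The observation follows.

    Combining these observations with \eqref{eq:class}, we find that
    the proportion of admissible $c$ for which $N_c$ has a short vector
    is at most
    \begin{equation*}
        (2d+1)^{(a+1)^2}\,2^{-d/16}.
    \end{equation*}
    Since $a\le9d^{1/3}$, this tends to zero.
\end{proof}

\begin{proposition}\label{pr:wide}
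    There are at most $C^dd^{d/8}$ values of $c$ for which $M_c$ is not
    wide.
\end{proposition}

\begin{proof}
    Set $I_c=\Mf M_c$. Since $Q$ is odd and $[\Mf:\Lambda]$ divides
    $4$, we have $\Mf/I_c\cong\Omega$ as $R$-modules and
    $M_c=I_c\cap\Lambda$. In particular $I_c$ determines $c$.

    Suppose that $m\in M_c$ and $v\in N_c$ are nonzero and that
    $|\langle\gamma m,v\rangle|\le4$ for all $\gamma\in\Gamma$. The map
    \begin{equation*}
        M_c\to\Lambda,\qquad
        y\mapsto\sum_{\gamma\in\Bc}\langle\gamma^{-1}y,v\rangle\,\gamma
    \end{equation*}
    is $\Lambda$-linear and nonzero. It is therefore right
    multiplication by some $u_c\in\Hq^\times$. Then $I_cu_c$ is a left
    ideal of $\Mf$ containing $\beta=mu_c$, a nonzero element of
    $\Lambda$ with coefficients in $[-4,4]$. There are fewer than $9^d$
    such $\beta$. By the Divisor Lemma~\eqref{le:div}, there are at
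    most $C^dd^{d/8}$ possibilities for the ideal $I_cu_c$.

    It remains to show that a given ideal $I$ equals $I_cu_c$ for at
    most $C^d$ values of $c$. For two such values $c$ and $c'$, the
    element $u=u_cu_{c'}^{-1}$ satisfies $I_cu=I_{c'}$. Right
    multiplication by $u$ has determinant $\Nrd(u)^2$ over the center
    of $\Hq$, and $I_c$ and $I_{c'}$ have the same index ideal in $\Mf$
    over $R$. Hence $\Nrd(u)\in R^\times$. The group
    $R^\times/R^{\times2}$ has order $2^{d/4}$, and so we may divide
    our values into at most $2^{d/4}$ sets, within each of which
    $\Nrd(u)$ is always the square of a unit.

    Fix $c$ in one of these sets. For each $c'$ in the same set we may
    divide $u$ by a unit of $R$ and assume that $\Nrd(u)=1$, so that
    $\|u\|=1$. This element $u$ determines $c'$, and it lies in
    \begin{equation*}
        L=\{y\in\Hq\mid I_cy\subset\Mf\}.
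    \end{equation*}
    We have $L\Gamma=L$. Since $I_c$ is locally principal,
    $[L:\Mf]=[\Mf:I_c]=Q^2$, and the covolume of $L$ is at least
    $1/(4Q^2)\ge(2a)^{-d}$. By the Unit Vector Lemma~\eqref{le:unit},
    the set has at most
    \begin{equation*}
        2\exp\left(400\pi(\log d+2)^2a^2\right)
    \end{equation*}
    elements. Since $a\le9d^{1/3}$, this is at most $C^d$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{th:exist}}]
    By \eqref{eq:many} and Proposition~\ref{pr:tight}, for large $d$ at
    least $\frac12\,3^{-d}d^{d/6}$ of the ideals $M_c$ are tight. Since
    $1/6>1/8$, this eventually exceeds the bound of
    Proposition~\ref{pr:wide}. Hence some $M_c$ is both tight and wide,
    and Proposition~\ref{pr:free} supplies the isomorphism.
\end{proof}

\section{Proofs of Theorem~1 and Corollary~1}\label{se:main}

\begin{proof}[Proof of Theorem~{\rm\ref{th:main}}]
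    Choose $M$ as in Theorem~\ref{th:exist}. By Theorem~\ref{th:tight}
    there is a smooth projective variety $W$ with function field
    $\C(M)^\Gamma$ and with a full exceptional collection. By
    Corollary~\ref{co:wide}, $W$ is not ruled. This proves (1) and (3).

    For (2) we use the following form of Hilbert's Theorem~90. If
    $\Gamma$ acts faithfully by $\C$-automorphisms on a field $K$, and
    $V$ is a finite-dimensional complex representation of $\Gamma$,
    then $K\otimes_\C V$ has a $K$-basis of invariant vectors.
    Consequently $K(V)^\Gamma$ is purely transcendental over
    $K^\Gamma$.

    The field $\C(\Lambda)$ is generated by the functions
    $z_\gamma=(x^\gamma-1)/(x^\gamma+1)$, $\gamma\in\Gamma$, and
    $z_{-\gamma}=-z_\gamma$. Hence $\C(\Lambda)=\C(V)$ for the
    representation $V=\Lambda\otimes\C$. Taking $K=\C(M)$, we find that
    the function field of $W\times\Pj^d$ is
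    \begin{equation*}
        \C(M\oplus\Lambda)^\Gamma\cong\C(\Lambda\oplus\Lambda)^\Gamma
        =\C(V\oplus V)^\Gamma.
    \end{equation*}
    Now $V$ has a faithful summand $V_0$ of dimension $2$. Taking
    $K=\C(V_0)$, we see that the last field is purely transcendental
    over $\C(V_0)^\Gamma$. This is the function field of a unirational
    surface, which is rational by Castelnuovo's theorem. Therefore
    $W\times\Pj^d$ is rational.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{co:line}}]
    With $W$ as in Theorem~\ref{th:main}, let $k$ be least such that
    $W\times\Pj^k$ is rational. Then $1\le k\le d$. The variety
    $X=W\times\Pj^{k-1}$ is irrational, and $X\times\Pj^1$ is rational.
    By the projective bundle formula \cite{Or}, $X$ has a full
    exceptional collection.
\end{proof}

\end{document}
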